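\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medbreak\noindent\textit{Step #1: #2.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Leray-Lions existence theorem\\ in the sharp range of $p,q$-growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet problem for $\dv a(x,u,Du)=b(x,u,Du)$ under
$p$-ellipticity and $q$-growth, $1<p\le q$. Let
$\kappa=\max\{1,\frac{p-1}{n-1}\}$. Under summability conditions on the data, a
distributional solution exists for every $q$. For Lipschitz vector fields of the
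type considered by Cupini, Marcellini and Mascolo, who require
$2\le p\le q<\min\{p+1,\,p+\frac pn\}$, this solution belongs to
$W^{1,\infty}_{\loc}\cap W^{2,2}_{\loc}$ as soon as $q<p+2\kappa$. For vector
fields that are only $\alpha$-H\"older continuous in $(x,u)$, it is locally
Lipschitz if $q<p+\alpha\kappa$. Both bounds are sharp for all $n$ and $p$: above
them there may be no solution in $W^{1,p}_0\cap W^{1,q}_{\loc}$. The cases of
equality are left open.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded open subset of $\R^n$, $n\ge2$. The existence theorem
of Leray and Lions concerns the Dirichlet problem
\begin{equation}\label{D}
\left\{
\begin{array}{ll}
\dv a(x,u,Du)=b(x,u,Du) & \text{in }\Omega,\\
u=0 & \text{on }\partial\Omega,
\end{array}\right.
\end{equation}
when one exponent governs both the ellipticity and the growth of $a$. We record
it, together with the classical regularity of the solution, in the form needed
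below. Throughout, $\jp\xi=(1+|\xi|^2)^{1/2}$, and $a_\xi$ is the Jacobian matrix
of $a$ with respect to $\xi$.

\begin{theorem}[{\cite[Th\'eor\`eme 2]{LL}, \cite[Chapter 4]{LU}, \cite{To}}]\label{classical}
Let $q>1$, let $b$ be a bounded Carath\'eodory function, and let $a$ be smooth in
$\Omega\times\R\times\R^n$, with
\[
a_\xi\lambda\cdot\lambda\ge c^{-1}\jp\xi^{q-2}|\lambda|^2,\qquad
|a|+|a_x|+|a_u|+\jp\xi|a_\xi|\le c\jp\xi^{q-1}.
\]
Then \eqref{D} has a weak solution
$u\in W_0^{1,q}(\Omega)\cap L^\infty(\Omega)\cap C^1(\Omega)$.
\end{theorem}

Anisotropic operators, operators with variable exponent and the \textit{double
phase} field
\begin{equation}\label{dp}
a(x,\xi)=\jp\xi^{p-2}\xi+\mu(x)\jp\xi^{r-2}\xi,\qquad \mu\ge0,\quad r>p,
\end{equation}
fall outside this statement. They are elliptic with an exponent $p$ and grow with
a larger exponent $q$, and one looks for solutions in
$W_0^{1,p}(\Omega)\cap W^{1,q}_{\loc}(\Omega)$.

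For Lipschitz fields $a=a(x,\xi)$, such solutions were found by Marcellini
\cite{M91} when $2\le p\le q<p+\frac{2p}{n}$, and by Cupini, Marcellini and
Mascolo \cite{CMM14} when $q\le p+1$ and $(n-p)q<(n-1)p$. In \cite{CMM}, relying
on the estimates of \cite{CMM24}, the latter authors allowed $a$ to depend on $u$
and obtained a solution in $W^{1,\infty}_{\loc}\cap W^{2,2}_{\loc}$ for
\begin{equation}\label{old}
2\le p\le q<\min\Big\{p+1,\ p+\frac pn\Big\},\qquad b=b(x).
\end{equation}
They also asked for an extension to $b=b(x,u,Du)$. For variational integrals with
$\alpha$-H\"older coefficients, De Filippis and Mingione \cite{DM} proved
Lipschitz bounds when $q<p+\alpha\frac pn$.

We show that for problem \eqref{D} the ratio $\frac pn$ is to be replaced by
\begin{equation}\label{kappa}
\kappa:=\max\Big\{1,\ \frac{p-1}{n-1}\Big\},
\end{equation}
which is strictly larger unless $p=n$. Theorem \ref{main} gives a locally
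Lipschitz solution for $q<p+2\kappa$ in the Lipschitz setting and for
$q<p+\alpha\kappa$ in the H\"older setting. It holds for all $p>1$ and allows
$b=b(x,u,Du)$. For instance, if $p=2$ the bound $q<2+\frac2n$ in \eqref{old}
becomes $q<4$ in every dimension, and if $n=2\le p$ the bound $q<p+1$ becomes
$q<3p-2$. Theorem \ref{sharp} shows that neither bound can be raised.

The proof rests on two estimates. The first is
$|u(x)-u(y)|\le H|x-y|^{1-1/\kappa}$, and it holds for every $q$. The second
compares the increments of $u$ with steps $h$ and $2h$. The set where the
difference quotient with step $h$ exceeds the supremum of the one with step $2h$
contains no segment of length $h$ in the direction of the increment. On so narrow
a set the equation leaves room only for a small excess, and these excesses are
summable over dyadic $h$.

\section{Existence under general $p,q$-growth}

Let $1<p\le q$. The vector field $a$ is continuous in $\Omega\times\R\times\R^n$
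and locally Lipschitz in $\xi$, and $b$ is a Carath\'eodory function. Conditions
on derivatives are meant almost everywhere. We call a condition \textit{local}
if, for every ball $B\Subset\Omega$ and every $L>0$, it holds for $x,y\in B$,
$|u|,|v|\le L$ and $\xi\in\R^n$, with a constant $M'$ depending on $B$ and $L$.

We assume the \textit{ellipticity condition} and the local \textit{growth
condition}
\begin{equation}\label{ell}
a_\xi\lambda\cdot\lambda\ge m\jp\xi^{p-2}|\lambda|^2,\qquad
|a_\xi|\le M'\jp\xi^{q-2},
\end{equation}
where $m>0$ does not depend on $(x,u)$. For some $M>0$ and $0\le\beta<p-1$ we
require
\begin{equation}\label{low}
\begin{gathered}
|a(x,u,0)-a(x,0,0)|\le M(1+|u|)^{p-1},\\
|b(x,u,\xi)|\le g(x)+M(|u|+|\xi|)^\beta .
\end{gathered}
\end{equation}
With $a_0:=|a(\cdot,0,0)|$, the summability assumptions are
\begin{equation}\label{sum}
a_0\in L^{p'}(\Omega),\qquad g\in L^{s_0}_{\loc}(\Omega)\cap L^{s_1}(\Omega),
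\end{equation}
where $n<s_0<\infty$, $s_1>1$ and $s_1\ge\frac{np}{np-n+p}$. If $p\le n$ we also
assume \textit{one} of the following conditions, which serve only to bound $u$
locally.
\begin{itemize}
\item[(B1)] $g+a_0^{p'}\in L^{s_2}(\Omega)$ for some $\frac np<s_2<\infty$.
\item[(B2)] $(n-p)q<(n-1)p$, and $|a(x,u,\xi)|\le M_B(1+|u|+|\xi|)^{q-1}$ on
$B\times\R\times\R^n$ for every ball $B\Subset\Omega$.
\end{itemize}

For regularity we need a continuity condition in $(x,u)$. Put
$\mathsf d=|x-y|+|u-v|/\jp\xi$. We ask that, for some $\alpha\in(0,1]$ and
$\tau\ge\frac{q-p}2$, locally
\begin{equation}\label{C}
\begin{gathered}
|a(x,u,\xi)-a(y,v,\xi)|\le M'(t^\alpha+t)\jp\xi^{p-1},\qquad
t:=\mathsf d\,\jp\xi^\tau,\\
|a_\xi-a_\xi^T|\le M'\jp\xi^{p-2+\tau}.
\end{gathered}
\end{equation}
There are two main cases. Condition \eqref{C} holds with $\tau=\frac{q-p}2$ if
$a$ is locally Lipschitz and, locally,
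\begin{equation}\label{L}
|a_\xi-a_\xi^T|+|a_u|\le M'\jp\xi^{\frac{p+q-4}2},\qquad
|a_x|\le M'\jp\xi^{\frac{p+q-2}2}.
\end{equation}
It holds with $\tau=\frac{q-p}\alpha$, and no symmetry is then needed, if locally
\begin{equation}\label{H}
|a(x,u,\xi)-a(y,v,\xi)|\le M'\,\mathsf d^\alpha\jp\xi^{q-1}.
\end{equation}

A \textit{distributional solution} of \eqref{D} is a function
$u\in W_0^{1,p}(\Omega)$ such that $a(x,u,Du)$ and $b(x,u,Du)$ are locally
integrable and
\begin{equation}\label{weak}
\int_\Omega a(x,u,Du)\cdot D\varphi\,dx+\int_\Omega b(x,u,Du)\,\varphi\,dx=0
\qquad\forall\,\varphi\in C_0^\infty(\Omega).
\end{equation}
If $u$ is locally Lipschitz, \eqref{weak} extends by density to
$\varphi\in W_0^{1,q}(\Omega')$, $\Omega'\Subset\Omega$. Then $u$ is a weak
solution in the sense of \cite{CMM}.

\begin{theorem}\label{main}
Assume \eqref{ell}--\eqref{sum} and, if $p\le n$, either {\rm(B1)} or {\rm(B2)}.
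\begin{itemize}
\item[\rm(i)] Whatever the value of $q$, problem \eqref{D} has a distributional
solution $u\in W_0^{1,p}(\Omega)\cap L^\infty_{\loc}(\Omega)$ with
$a(x,u,Du)\cdot Du\in L^1(\Omega)$.
\item[\rm(ii)] If \eqref{C} holds with $\tau<\kappa$, this solution belongs to
$W^{1,\infty}_{\loc}(\Omega)$. If moreover $a$ is locally Lipschitz, it belongs to
$W^{2,2}_{\loc}(\Omega)$. On every $\Omega'\Subset\Omega$ the corresponding norms
are bounded in terms of $\Omega'$ and the data.
\end{itemize}
In particular, \eqref{D} has a weak solution in
$W_0^{1,p}(\Omega)\cap W^{1,\infty}_{\loc}(\Omega)$ if
\begin{equation}\label{range}
\text{\eqref{L} holds and } q<p+2\kappa,\qquad\text{or}\qquad
\text{\eqref{H} holds and } q<p+\alpha\kappa .
\end{equation}
\end{theorem}

\begin{theorem}\label{sharp}
Let $p>1$, $0<\alpha\le1$, $r>p+\alpha\kappa$ and $\Omega\supset[-2,3]^n$. There
are a nonnegative $\mu\in C^{0,\alpha}(\Omega)$ with compact support and
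$b\in C_0^\infty(\Omega)$ such that problem \eqref{D} for the field \eqref{dp} has
no distributional solution in $W_0^{1,p}(\Omega)\cap W^{1,r}_{\loc}(\Omega)$.
\end{theorem}

These data satisfy \eqref{ell}--\eqref{sum}, (B1) and \eqref{H} with $q=r$. If
$\alpha=1$, they satisfy the same conditions and \eqref{L} with $q=2r-p$. Hence,
whenever the inequality in either alternative of \eqref{range} is strictly
reversed, existence in $W_0^{1,p}\cap W^{1,q}_{\loc}$ fails for some admissible
data.

\begin{remark}
Theorem \ref{main} contains the existence and regularity assertions of
\cite[Theorem 2.1]{CMM}. The hypotheses there are \eqref{old}, the ellipticity in
\eqref{ell}, the local bounds \eqref{L} on $a_\xi-a_\xi^T$ and $a_x$, the global
bounds
\[
|a_\xi|\le M\jp\xi^{q-2}+M|u|^{\alpha_0},\qquad
|a_u|\le M\jp\xi^{\frac{p+q-4}2}+M|u|^{\beta_0-1}
\]
with $0\le\alpha_0\le\frac{2(q-2)}{q-p+2}$ and $0\le\beta_0<p-1$, and summability
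conditions that include $a_0\in L^{p'q'}$ and $b\in L^{q'}\cap L^{s_0}_{\loc}$.
(For $\beta_0=0$ we read the nonintegrable term $|u|^{-1}$ as $(1+|u|)^{-1}$.)
They give \eqref{ell}--\eqref{sum} with $s_1=q'$, and they give (B2) because
$\alpha_0\le q-2$. They also give \eqref{C} with $\tau=\frac{q-p}2$. Indeed the
term $|u|^{\beta_0-1}$ is absorbed in \eqref{L} unless $0<\beta_0<1$, and then it
contributes $c|u-v|^{\beta_0}\le c\,t^{\beta_0}\jp\xi^{p-1}$.

If $p(p+1)\ge2n$, in particular if $n\le3$, the inequality $q<p+2$ implies
$(n-p)q<(n-1)p$. In that case the restrictions on $q$ in \eqref{old} can be
replaced by $q<p+2\kappa$ with no change in the other hypotheses of \cite{CMM}.
\end{remark}

\begin{remark}
When equality holds in \eqref{range}, part (i) provides a solution, but we have
not been able to decide whether it is locally Lipschitz. We also do not claim
that the exponent in (B2) is optimal. Conditions such as (B1) and (B2) are
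motivated by the unbounded local solutions in \cite{M91}.
\end{remark}

We close this section with the related literature. For bounded solutions the gap
$2$ goes back to Ladyzhenskaya and Ural'tseva \cite{LU70}, whose conditions
involve derivatives of $a_\xi$. See \cite{Ch,Bi} for bounded minimizers and
\cite{DF} for the necessity of this gap at linear growth. For autonomous
integrals the range $q<p+\frac{2p}{n-1}$ is available \cite{BS}, so the sharpness
above refers to nonautonomous fields. Limit cases with Sobolev coefficients are
treated in \cite{EMMP}.

For double phase integrals, it was shown in \cite{CM,BCM} that boundedness or
H\"older continuity of a minimizer enlarges the admissible gap. The number
$\alpha\kappa$ appears in the examples of the Lavrentiev gap by Balci, Diening
and Surnachev \cite{BDS}, which follow \cite{Zh,ELM,FMM}. The proof of Theorem
\ref{sharp} uses their geometry. Optimal approximation results for double phase
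and generalized Orlicz energies with $p>n$ are due to H\"ast\"o and Ok \cite{HO}.
The H\"older exponent $\frac{p-n}{p-1}$ was obtained by Baroni \cite{Ba}, by
truncations, for standard growth and measure data. In contrast with these works
on double phase energies, Theorem \ref{main} assumes no variational or radial
structure, and the ratio of the eigenvalues of $a_\xi$ may be unbounded.

\section{Proof of Theorem \ref{main}}

Let $T_l(s)=\max\{-l,\min\{s,l\}\}$, and let $\Omega_k\Subset\Omega$ be open sets
increasing to $\Omega$. Let $\hat a_k$ be the mollification of $a(x,T_k(u),\xi)$
in all the variables. The radius is taken less than $1/k$, and so small that
$\hat a_k$ is defined for $x$ near $\overline{\Omega}_k$ and
$|\hat a_k(x,u,0)-a(x,T_k(u),0)|\le1$ on $\Omega_k\times\R$. Set
\[
a_k=\hat a_k+\tfrac1k\jp\xi^{q-2}\xi,\qquad b_k=T_k(b).
\]
Then $a_k\to a$ locally uniformly. The fields $a_k$ satisfy \eqref{ell}, as well
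as \eqref{C} and (B2) when these are assumed, with constants independent of $k$.
Moreover
\begin{equation}\label{ak0}
|a_k(x,u,0)|\le a_0(x)+(M+1)(1+|u|)^{p-1}.
\end{equation}
Theorem \ref{classical} applies in $\Omega_k$, with constants depending on $k$. It
gives a bounded solution $u_k\in W_0^{1,q}(\Omega_k)\cap C^1(\Omega_k)$ of the
\textit{approximated problem}
\begin{equation}\label{Dk}
\dv\sigma_k=f_k,\qquad \sigma_k:=a_k(x,u_k,Du_k),\quad f_k:=b_k(x,u_k,Du_k).
\end{equation}
We extend $u_k$, $\sigma_k$ and $f_k$ by zero.

Steps 1--3 contain estimates that hold for every $q$, and Step 4 deduces part
(i). Steps 5--7 prove part (ii). Constants $c$ are independent of $k$, and
statements on a ball are meant for $k$ large. Except in Step 4 we write
$u,\sigma,f$ for $u_k,\sigma_k,f_k$.

\begin{lemma}\label{alg}
For $x\in\Omega_k$, $u\in\R$, $\xi,\zeta\in\R^n$ and $\lambda\ge0$ we have,
omitting $(x,u)$ from the notation,
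\begin{gather}
(a_k(\xi)-a_k(\zeta))\cdot(\xi-\zeta)\ge
c^{-1}(1+|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\label{mon}\\
a_k(\xi)\cdot\xi\ge c^{-1}|\xi|^p-c\big(a_0^{p'}+(1+|u|)^p\big),\label{coer}\\
\lambda|a_k(\xi)|\le a_k(\xi)\cdot\xi
+(\lambda+|\xi|)\max_{|\zeta|=\lambda}|a_k(\zeta)|.\label{flux}
\end{gather}
\end{lemma}

\begin{proof}
Integrating the ellipticity condition along a segment gives \eqref{mon}. Taking
$\zeta=0$ and using \eqref{ak0} and Young's inequality gives \eqref{coer}. By
\eqref{mon},
$a_k(\xi)\cdot\zeta\le a_k(\xi)\cdot\xi+a_k(\zeta)\cdot(\zeta-\xi)$. The maximum
over $|\zeta|=\lambda$ gives \eqref{flux}.
\end{proof}

\step{1}{Global energy estimate} We claim that
\begin{equation}\label{energy}
\int_\Omega\big(|Du|^p+|\sigma\cdot Du|+|f|\big)\,dx\le c .
\end{equation}
Let $E=\|Du\|_{L^p(\Omega)}$, and suppose first that $E\ge1$. By \eqref{low},
\eqref{sum} and Sobolev's inequality, $\int|f|\le cE^\beta$ and
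$\int|fu|\le cE^{\beta+1}$. Testing \eqref{Dk} with $u$ and using \eqref{coer}
gives $E^p\le c(\|u\|_p^p+E^{\beta+1})$. Since $\beta+1<p$, either $E\le c$ or
\begin{equation}\label{alt}
E\le c_1\|u\|_p .
\end{equation}
In the second case we use a logarithmic estimate, as in \cite{Bo}. Put
$l=E^{\beta/(p-1)}\ge1$ and test with $\int_0^u(l+|s|)^{-p}\,ds$, whose modulus is
at most $l^{1-p}/(p-1)$. By \eqref{coer},
\[
\int_\Omega\big|D\log(1+|u|/l)\big|^p\,dx\le c\,(1+l^{1-p}E^\beta)\le c .
\]
By Poincar\'e's inequality, $|\{|u|>Nl\}|\le c\log^{-p}(1+N)$ for every $N>0$.
Choose $p_1>p$ with $W_0^{1,p}\subset L^{p_1}$. Then
\[
\|u\|_p\le cNl+c\,(\log(1+N))^{\frac p{p_1}-1}E .
\]
For $N$ large, \eqref{alt} yields $E\le cE^{\beta/(p-1)}$. So $E\le c$ in all
cases. Finally $\int\sigma\cdot Du=-\int fu\le c$, and the negative part of
$\sigma\cdot Du$ is controlled by \eqref{coer}. This proves \eqref{energy}.

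\step{2}{Local boundedness} We claim that $u$ is bounded on compact subsets of
$\Omega$, uniformly in $k$. For $p>n$ this follows from \eqref{energy}. Let
$p\le n$, $w=1+|u|$ and $\Gamma=1+g+a_0^{p'}$. Under (B1) put $\nu=p$, $s=s_2$ and
$\eta\equiv1$. Under (B2) put $\nu=(q-1)p'\ge q$ and $s=s_0$, and let
$0\le\eta\le1$ be a cutoff function in a fixed ball $B_R\Subset\Omega$.

For $p<n$, the inequality in (B2) says exactly that $\nu<\frac{np}{n-p}$. So in
both cases we can fix $\chi>s'$ with $p\chi>\nu$ and $W_0^{1,p}\subset L^{p\chi}$.
For $\gamma\ge0$, testing with $\eta^\nu(w^{\gamma+1}-1)\operatorname{sign}u$ gives
\[
\int\eta^\nu w^\gamma\,\sigma\cdot Du\le
\nu\int\eta^{\nu-1}w^{\gamma+1}|\sigma||D\eta|+\int\eta^\nu w^{\gamma+1}|f| .
\]
Under (B2) we apply \eqref{flux} with $\lambda=2\nu w|D\eta|/\eta$. By Young's
inequality, where $\eta>0$,
\[
\nu w|\sigma||D\eta|/\eta\le\tfrac12\,\sigma\cdot Du+\varepsilon|Du|^p
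+c_\varepsilon(w+\lambda)^\nu .
\]
Also $w|f|\le\varepsilon|Du|^p+c_\varepsilon\Gamma w^p$. Set
$z=\eta^{\nu/p}w^{1+\gamma/p}$ and $K=1+\sup|D\eta|$. Using \eqref{coer} we get
\[
\int|Dz|^p\le c(1+\gamma)^p
\Big(\int\Gamma z^p+K^\nu\int_{\supp\eta}w^{\gamma+\nu}\Big).
\]
Since $\Gamma\in L^s$ on the relevant set and $1<s'<\chi$, interpolation gives
$\int\Gamma z^p\le\varepsilon\|z\|_{p\chi}^p+c\,\varepsilon^{-c}\|z\|_p^p$. By
Sobolev's inequality, applied to $z-1$ under (B1),
\[
\|z\|_{p\chi}^p\le c(1+\gamma)^cK^\nu\int_{\supp\eta}w^{\gamma+\nu}.
\]
Define $m_0=p\chi$ and $m_{j+1}=(m_j-\nu+p)\chi$. Then
$m_j=m_*+(m_0-m_*)\chi^j$, where $m_*=\frac{(\nu-p)\chi}{\chi-1}<m_0$. Let $I_j$ be
the integral of $w^{m_j}$ over $B_{(1+2^{-j})R/2}$, or over $\Omega$ under (B1).
With $\gamma=m_j-\nu$ we obtain $I_{j+1}\le(c^{j+1}I_j)^\chi$, hence
$I_j^{\chi^{-j}}\le cI_0$. Letting $j\to\infty$ gives $w^{m_0-m_*}\le cI_0\le c$ on
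$B_{R/2}$, or on $\Omega$ under (B1).

\step{3}{The flux and the oscillation} By \eqref{flux} and Step 2, on every
compact subset of $\Omega$ and for every $\lambda\ge1$,
\begin{equation}\label{equi}
|\sigma|\le\lambda^{-1}|\sigma\cdot Du|+c_\lambda(1+|Du|).
\end{equation}
In view of \eqref{energy}, the fluxes $\sigma_k$ are locally bounded in $L^1$ and
locally equi-integrable.

Fix a ball with $R\le1$ and $B_{4R}\Subset\Omega$. We claim that, for some $H\ge1$
independent of $k$,
\begin{equation}\label{osc}
|u(x)-u(y)|\le H|x-y|^{1-1/\kappa}\qquad\forall\,x,y\in B_R .
\end{equation}
For $p\le n$ this is Step 2. Let $p>n$, so that $1-\frac1\kappa=\frac{p-n}{p-1}$.
For $x_0\in B_R$ and $0<\rho\le2R$ put
\[
\omega=\sup_{B_\rho(x_0)}|u-u(x_0)|,\qquad l=\omega+\rho .
\]
For $\lambda\in(0,1)$ consider the cone $\phi_\lambda=u(x_0)+\lambda|x-x_0|$ and
the set
\[
E_\lambda=\{x\in B_{4R}:|u-\phi_\lambda|<l\}\supset B_\rho(x_0).
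\]
For fixed $x$, the values of $\lambda$ with $x\in E_\lambda$ have measure at most
$2l/|x-x_0|$. This function of $x$ is integrable because $n\ge2$. By Fubini's
theorem we can therefore choose $\lambda$ with $|E_\lambda|\le cl$.

Take a cutoff function $\eta$ in $B_{4R}$ with $\eta=1$ on $B_{3R}$, and test
\eqref{Dk} with $\eta\,T_l(u-\phi_\lambda)$. We obtain
\[
\int_{E_\lambda}\eta\,\sigma\cdot(Du-D\phi_\lambda)
\le l\int\big(|\sigma||D\eta|+|f|\big)\le cl .
\]
Since $|D\phi_\lambda|\le1$, \eqref{mon} gives
$\sigma\cdot(Du-D\phi_\lambda)\ge c^{-1}|Du|^p-c$. Hence
$\int_{B_\rho(x_0)}|Du|^p\le c(l+|E_\lambda|)\le cl$, and by Morrey's inequality
$\omega^p\le c\rho^{p-n}(\omega+\rho)$. Thus either $\omega\le\rho$ or
$\omega^{p-1}\le c\rho^{p-n}$, which proves \eqref{osc}.

\step{4}{Passage to the limit} Along a subsequence, $u_k$ converges weakly in
$W_0^{1,p}(\Omega)$ and a.e. to some $u\in L^\infty_{\loc}(\Omega)$. We show that
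the gradients converge in measure, by a variant of the truncation argument of
\cite{BM}. Let $\phi\in C^1(\R^n)$ and $0\le\eta\in C_0^\infty(\Omega)$, and put
\[
e_k=\big(\sigma_k-a_k(x,u_k,D\phi)\big)\cdot(Du_k-D\phi)\ge0 .
\]
Testing with $\eta\,T_\delta(u_k-\phi)$ gives
$\int\eta\,\sigma_k\cdot DT_\delta(u_k-\phi)\le c\delta$. On $\supp\eta$ the fields
$a_k(x,u_k,D\phi)$ are uniformly bounded and converge a.e., while
$DT_\delta(u_k-\phi)\rightharpoonup DT_\delta(u-\phi)$ in $L^p$. Therefore
\[
\limsup_{k\to\infty}\int_{\{|u_k-\phi|<\delta\}}\eta\,e_k
\le c\delta+c\int_{\{0<|u-\phi|<\delta\}}|Du-D\phi| ,
\]
and the right hand side tends to $0$ with $\delta$.

On the set $Z=\{u=\phi\}$ we have $u_k-\phi\to0$ a.e., so $\eta e_k\to0$ in measure
on $Z$. By \eqref{mon}, $Du_k\to D\phi=Du$ in measure on $Z\cap\{\eta>0\}$. The
function $\phi$ can be chosen so that $|\Omega\setminus Z|$ is arbitrarily small
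\cite[Section 6.6]{EG}. Hence $Du_k\to Du$ a.e. in $\Omega$ along a further
subsequence.

By \eqref{equi}, \eqref{low} and Vitali's theorem, $\sigma_k\to a(x,u,Du)$ and
$f_k\to b(x,u,Du)$ in $L^1_{\loc}(\Omega)$. This gives \eqref{weak}. By Fatou's
lemma $a(x,u,Du)\cdot Du\in L^1(\Omega)$, and part (i) is proved.

\step{5}{Comparison of two consecutive increments} From now on \eqref{C} holds
with $\tau<\kappa$, and $u$ stands again for $u_k$. Condition \eqref{C} persists
when $\tau$ is increased, and $2-p<1\le\kappa$. So we may suppose that
$p-2+\tau\ge0$. Put
\[
\bar p=\max\{p,2\},\qquad
\epsilon=\frac1{3\bar p}\min\Big\{\alpha\Big(1-\frac\tau\kappa\Big),\
1-\frac n{s_0}\Big\}.
\]
Let $B_R$ be as in \eqref{osc}, let $R/2\le\rho_1<\rho_2\le R$, and set
\[
G=\sup_{B_{\rho_2}}|Du|,\qquad h_0=(4H/G)^\kappa .
\]
We suppose $G\ge4H$, so that $h_0\le1$. Fix a unit vector $e$ and write
$W_h(x)=u(x+he)-u(x)$.

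\begin{lemma}\label{key}
There is a constant $N$, independent of $k$, $\rho_2$, $G$ and $e$, with the
following property. If $0<h\le h_0$, $h^\epsilon<\rho\le\rho_2-2h$, $\ell\ge0$ and
$W_{2h}\le2h\ell$ in $B_\rho$, then
\[
W_h\le h\,(\ell+NGh^\epsilon)\qquad\text{in }B_{\rho-h^\epsilon}.
\]
\end{lemma}

The lemma is a maximum principle in narrow sets. It is in the spirit of the
doubling method of Ishii and Lions \cite{IL}, but it needs no continuity of
$a_\xi$.

\begin{proof}
We first write the equation for $W=W_h$. Let $F$ be the gradient of the Newtonian
potential of $f\mathbf 1_{B_{\rho_2}}$. Then $\dv(\sigma-F)=0$ in $B_{\rho_2}$. By
the Calder\'on-Zygmund and Morrey inequalities and by \eqref{low},
\[
[F]_{C^{0,1-n/s_0}}\le c\|DF\|_{s_0}\le c\|f\|_{L^{s_0}(B_{\rho_2})}\le cG^{p-1}.
\]
Subtracting the equations at $x$ and at $y=x+he$ gives
\begin{equation}\label{Weq}
\dv(A\,DW+\Phi)=0\qquad\text{in }B_\rho,
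\end{equation}
where
\begin{align*}
A&=\int_0^1(a_k)_\xi\big(x,u(x),Du(x)+\theta DW(x)\big)\,d\theta,\\
\Phi&=a_k(y,u(y),Du(y))-a_k(x,u(x),Du(y))-F(y)+F(x).
\end{align*}

To estimate $\Phi$, put $V=\jp{Du(y)}\le2G$. Since $|u(y)-u(x)|\le Gh$, the number
$t$ in \eqref{C} satisfies $t\le3GhV^{\tau-1}$. For $\nu\in\{\alpha,1\}$ the
exponent
\[
p-1+\nu(\tau-1)=(1-\nu)(p-1)+\nu(p-2+\tau)
\]
is nonnegative, so $t^\nu V^{p-1}\le c(hG^\tau)^\nu G^{p-1}$. The condition
$h\le h_0$ means $G\le4Hh^{-1/\kappa}$. Therefore
\begin{equation}\label{Phi}
hG^\tau\le ch^{1-\tau/\kappa},\qquad |\Phi|\le cG^{p-1}h^{3\bar p\epsilon}.
\end{equation}

Next let $Q=A\,DW\cdot DW$. Split $(a_k)_\xi$ into its symmetric and antisymmetric
parts. By \eqref{ell}, \eqref{C} and $q\le p+2\tau$,
\[
|(a_k)_\xi\lambda\cdot\zeta|\le
c\,\big((a_k)_\xi\lambda\cdot\lambda\big)^{1/2}\jp\xi^{\frac{p-2}2+\tau}|\zeta| ,
\]
and the last exponent is nonnegative. Integrating in $\theta$, and using also
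\eqref{mon}, we find
\begin{equation}\label{Q}
|A\,DW\cdot\zeta|\le c\,Q^{1/2}G^{\frac{p-2}2+\tau}|\zeta|,\qquad
Q\ge c^{-1}G^{p-\bar p}|DW|^{\bar p}.
\end{equation}

Let $l\ge h\ell$ and $\rho'\le\rho$. Let $\eta\in C_0^\infty(B_{\rho'})$ satisfy
$0\le\eta\le1$ and $|D\eta|\le K$, with $K\ge1$. Put
\[
z=\eta^2(W-l)_+,\qquad S=\{W>l\}\cap B_{\rho'}.
\]
We have $(W-l)_+\le Gh$ and $|Dz|\le4GK$. Test \eqref{Weq} with $z$. By
\eqref{Phi}, \eqref{Q} and Young's inequality,
\[
\int_S\eta^2Q\le c\big(G^{p+2\tau}h^2K^2+G^ph^{3\bar p\epsilon}K\big)|S|
\le cG^pK^2h^{3\bar p\epsilon}|S| .
\]
By the second inequality in \eqref{Q} and H\"older's inequality,
\begin{equation}\label{Dz}
\int|Dz|\le\int_S\eta^2|DW|+2GhK|S|\le cGKh^{3\epsilon}|S| .
\end{equation}

We now use the hypothesis. If $z$ were positive both at $x$ and at $x+he$, then
$x\in B_\rho$ and
\[
W_{2h}(x)=W_h(x)+W_h(x+he)>2h\ell,
\]
which is excluded. Hence, on every line parallel to $e$, the components of
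$\{z>0\}$ have length at most $h$. As $z$ vanishes at their endpoints,
$\int z\le h\int|Dz|$. Sobolev's inequality gives also
$\int z\le c|S|^{1/n}\int|Dz|$. We take the geometric mean of these two bounds with
weights $1-\epsilon$ and $\epsilon$, and insert \eqref{Dz}:
\begin{equation}\label{DG}
\int z\le cGKh^{1+2\epsilon}|S|^{1+\epsilon/n}.
\end{equation}

Finally, set
\begin{gather*}
r_j=\rho-(1-2^{-j})h^\epsilon,\qquad l_j=h\ell+(1-2^{-j})NGh^{1+\epsilon},\\
Y_j=|\{W>l_j\}\cap B_{r_j}| .
\end{gather*}
Apply \eqref{DG} with $l=l_j$, $\rho'=r_j$, $\eta=1$ on $B_{r_{j+1}}$ and
$K=c\,2^jh^{-\epsilon}$. We obtain
\[
Y_{j+1}\le\frac cN\,4^j\,Y_j^{1+\epsilon/n},\qquad Y_0\le|B_1| .
\]
If $N$ is large in terms of $c$, $n$ and $\epsilon$, then $Y_j\to0$
\cite[Lemma 7.1]{Gi}. This is the assertion.
\end{proof}

\step{6}{The gradient bound} By \eqref{osc} and the choice of $h_0$,
\[
W_{h_0}\le Hh_0^{1-1/\kappa}=h_0\,G/4\qquad\text{in }B_{\rho_2-h_0}.
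\]
Let $h_j=2^{-j}h_0$ and $\Sigma=\sum_{j\ge1}h_j^\epsilon\le cG^{-\kappa\epsilon}$.
For a suitable constant $c_2\ge4H$, the condition
$G\ge c_2(\rho_2-\rho_1)^{-1/(\kappa\epsilon)}$ implies
\[
h_0+\Sigma\le\rho_2-\rho_1,\qquad N\Sigma\le\tfrac14 .
\]
In that case we apply Lemma \ref{key} successively with $h=h_1,h_2,\dots$, and find
\[
W_{h_j}\le h_j\big(\tfrac G4+NG\Sigma\big)\le h_j\,G/2
\qquad\text{in }B_{\rho_1},\ \text{for all }j .
\]
Letting $j\to\infty$ gives $Du\cdot e\le G/2$ in $B_{\rho_1}$, for every unit vector
$e$. Hence, whatever the size of $G$,
\[
\sup_{B_{\rho_1}}|Du|\le\frac12\sup_{B_{\rho_2}}|Du|
+\frac{c_2}{(\rho_2-\rho_1)^{1/(\kappa\epsilon)}} .
\]
Since $u_k\in C^1(\overline B_R)$, the iteration lemma \cite[Lemma 6.1]{Gi} yields
$\sup_{B_{R/2}}|Du_k|\le c$.

\step{7}{Second derivatives} Let $a$ be locally Lipschitz, and write \eqref{Weq}
with $\rho_2=R/2$. By Step 6, the matrix $A$ is bounded and uniformly elliptic and
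$|W_h|\le ch$. Also $\|\Phi\|_{L^2}\le ch$, because the $a_k$ are uniformly
Lipschitz on compact sets and $DF$ is bounded in $L^2$. Testing with $\eta^2W_h$
gives $\int_{B_{R/4}}|DW_h|^2\le ch^2$ for small $h$. Thus
$\|D^2u_k\|_{L^2(B_{R/4})}\le c$.

The bounds of Steps 6 and 7 pass to the limit function of Step 4. This completes
the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{sharp}}

We construct a source and a sink, joined by a channel on which $\mu>0$. For a
solution in $W^{1,r}_{\loc}$ the channel makes the energy small. On the other
hand, the channel is pinched along a fractal set, and this forces the energy to
be large.

\step{1}{The data} Put $N=\min\{p,n\}-1=(p-1)/\kappa$. The inequality
$r>p+\alpha\kappa$ is equivalent to $\frac{N+\alpha}{r-1}<\frac N{p-1}$, and
$\frac N{p-1}\le1$. So we can choose $\vartheta\in(0,1)$ with
\begin{equation}\label{theta}
\vartheta(p-1)<N,\qquad N+\alpha<\vartheta(r-1)<N+\alpha r .
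\end{equation}
Write $x=(y,t)\in\R^{n-1}\times\R$. Let $K_1\subset[0,1]^{n-1}$ be a product of
self-similar Cantor sets, of total dimension $n-1-N$, or a point if $N=n-1$. Let
$K_2\subset[0,1]$ be a self-similar Cantor set of dimension $1-\vartheta$. Denote by
$\nu_1,\nu_2$ their natural probability measures, and put
$\delta_1(y)=\dist(y,K_1)$, $\delta_2(t)=\dist(t,K_2)$. For all balls $B_\rho$, and
for $\rho\le1$ in the second column,
\begin{equation}\label{frac}
\begin{aligned}
\nu_1(B_\rho)&\le c\rho^{n-1-N},&\qquad |\{\delta_1<\rho\}|&\le c\rho^N,\\
\nu_2(B_\rho)&\le c\rho^{1-\vartheta},& |\{\delta_2<\rho\}|&\le c\rho^\vartheta .
\end{aligned}
\end{equation}
By \eqref{theta}, the functions $\delta_1^{-\vartheta(p-1)}$ and
$\delta_2^{-(N+\alpha)/(r-1)}$ are locally integrable.

Take $0\le\chi\in C_0^\infty(\Omega)$ with $\chi=1$ on $[-2,3]^n$, and
$\zeta\in C_0^\infty(\Omega)$ with $\zeta=1$ near $\supp\chi$. Define
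\[
\mu=\chi\,(\delta_2-\delta_1)_+^\alpha .
\]
Let $\varrho$ be a smooth probability density supported in the ball $B_{1/2}$ of
$\R^{n-1}$. For $t\in[-2,3]\setminus K_2$ put
\[
P_t(y)=\delta_2(t)^{1-n}\int\varrho\Big(\frac{y-y_0}{\delta_2(t)}\Big)\,d\nu_1(y_0).
\]
This is a probability density supported in $\{\delta_1\le\delta_2(t)/2\}$, where
$\mu\ge(\delta_2/2)^\alpha$. By \eqref{frac}, $P_t\le c\,\delta_2^{-N}$, and therefore
\begin{equation}\label{P}
P_t(y)\le c\,\delta_2(t)^{-N-\alpha}\mu(y,t).
\end{equation}
Let $\omega_+$ and $\omega_-$ be smooth probability densities supported in $(2,3)$
and $(-2,-1)$. Then $b_0=(\omega_+(t)-\omega_-(t))P_t(y)$ belongs to
$C_0^\infty(\Omega)$. We take $b=\Lambda b_0$ with $\Lambda\ge1$, and suppose that
$u\in W_0^{1,p}(\Omega)\cap W^{1,r}_{\loc}(\Omega)$ is a solution. The constants
below do not depend on $u$ or $\Lambda$.

\step{2}{Upper bound for the energy} For smooth $v$ consider the Lipschitz function
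\[
\bar v(t)=\iint v(y_0+\delta_2(t)z,\,t)\,\varrho(z)\,dz\,d\nu_1(y_0).
\]
For $t\notin K_2$ it equals $\int v(y,t)P_t(y)\,dy$. By Jensen's inequality and
\eqref{P}, for a.e. $t\in[-2,3]$,
\[
|\bar v'(t)|\le2\int|Dv|P_t\,dy
\le c\,\delta_2(t)^{-\frac{N+\alpha}r}\Big(\int\mu|Dv|^r\,dy\Big)^{1/r}.
\]
H\"older's inequality and the integrability of $\delta_2^{-(N+\alpha)/(r-1)}$ give
\begin{equation}\label{channel}
\Big|\int_\Omega b_0v\,dx\Big|\le\int_{-2}^3|\bar v'|\,dt
\le c\Big(\int_\Omega\mu|Dv|^r\,dx\Big)^{1/r}.
\end{equation}
By density, the inequality between the first and last members holds for
$v\in W^{1,r}_{\loc}(\Omega)$.

The function $u$ is admissible in \eqref{weak}. Indeed $\zeta u\in W^{1,r}$ has
compact support, while $(1-\zeta)u$ is a limit in $W^{1,p}$ of test functions
vanishing on $\supp\mu$. Put $\mathcal E=\int_\Omega(\jp{Du}^p+\mu\jp{Du}^r)\,dx$.
Testing with $u$ and using \eqref{channel} gives
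$\mathcal E\le c+c\Lambda\mathcal E^{1/r}$. Hence
\begin{equation}\label{upper}
\mathcal E\le c\Lambda^{r'} .
\end{equation}

\step{3}{Lower bound for the energy} Let $\psi$ be smooth and nondecreasing, with
$\psi=0$ on $(-\infty,-1]$ and $\psi=1$ on $[1,\infty)$. For $0<\varepsilon<1$ put
\[
\lambda(y)=\max\{\delta_1(y),\varepsilon\},\qquad
v_\varepsilon(y,t)=\int\psi\Big(\frac{t-t_0}{\lambda(y)}\Big)\,d\nu_2(t_0).
\]
This function is Lipschitz, takes values in $[0,1]$, and satisfies
\begin{equation}\label{Dv}
|Dv_\varepsilon|\le c\lambda^{-1}\nu_2([t-\lambda,t+\lambda]).
\end{equation}
Thus $|Dv_\varepsilon|\le c\lambda^{-\vartheta}$ and
$\int_\R|Dv_\varepsilon|\,dt\le c$, so that
\[
\int_\R|Dv_\varepsilon|^s\,dt\le c\lambda^{-\vartheta(s-1)}\qquad\text{for }s=p,r.
\]
The case $s=p$ shows that $\|D(\zeta v_\varepsilon)\|_p\le c$, uniformly in
$\varepsilon$.

By \eqref{Dv}, $\mu Dv_\varepsilon$ vanishes unless $\delta_1<\delta_2\le\lambda$,
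that is, unless $\delta_1<\delta_2\le\varepsilon$. The case $s=r$, together with
\eqref{frac} and \eqref{theta}, then gives
\[
\int_\Omega|\mu D(\zeta v_\varepsilon)|^r\,dx
\le c\,\varepsilon^{\alpha r-\vartheta(r-1)+N}\to0\qquad\text{as }\varepsilon\to0 .
\]
On $\supp b_0$ we have $\lambda\le\delta_2$. So there $v_\varepsilon=1$ for $t>2$
and $v_\varepsilon=0$ for $t<-1$, whence $\int b_0\zeta v_\varepsilon\,dx=1$.

We test the equation with $\zeta v_\varepsilon$ and let $\varepsilon\to0$. The term
containing $\mu$ tends to zero, because $\jp{Du}^{r-1}\in L^{r'}(\supp\mu)$. By
H\"older's inequality and \eqref{upper},
\[
\Lambda\le c\,\mathcal E^{1/p'}\le c\Lambda^{r'/p'} .
\]
Since $r'<p'$, this is impossible for $\Lambda$ large. Theorem \ref{sharp} is
proved.\qed

\end{document}
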